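# Vinogradov's mean value theorem with a single logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 2$ and $s=n(n+1)/2$. We prove that Weyl sums of degree $n$ and length $N$ with bounded coefficients have weak $L^{2s}$ norm $O_n(N^{1/2})$, with no loss. Consequently the critical Vinogradov system has $O_n(N^s\log N)$ solutions. For $n\ge3$, the best previous bounds lost factors larger than every power of $\log N$. The proof uses the fact that the high-frequency part of a square function for the moment curve lives on a cone.

## 1. Introduction

Throughout, $n\ge2$, $e(x)=e^{2\pi ix}$, $\mathbb T=\mathbb R/\mathbb Z$, and
$$\gamma(t)=(t,t^2,\dots,t^n),\qquad s=\frac{n(n+1)}2,\qquad r=s-n=\frac{n(n-1)}2 .$$
The critical Vinogradov mean value
$$J_{s,n}(N)=\int_{\mathbb T^n}\Big|\sum_{t=1}^N e(\alpha\cdot\gamma(t))\Big|^{2s}d\alpha$$
counts the solutions of $\gamma(t_1)+\dots+\gamma(t_s)=\gamma(t_{s+1})+\dots+\gamma(t_{2s})$ in integers $1\le t_i\le N$. The diagonal solutions give $J_{s,n}(N)\ge N^s$.

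### Previous results

The bound $J_{s,n}(N)\ll_\varepsilon N^{s+\varepsilon}$ was proved by Wooley [W1] for $n=3$ and by Bourgain, Demeter and Guth [BDG] for $n\ge4$. Wooley [W2] gave a second proof for all $n$. To our knowledge, the best quantitative forms for $n\ge 3$ are:

- $J_{6,3}(N)\ll N^6\exp(C\log N/\log\log N)$, due to Schippa [S];
- $J_{s,n}(N)\ll N^s\exp\big(C_n(\log N)^{1-1/(4n\log n+1)}\big)$, due to Johnsrude and Lin [JL, Theorem 1.5].

Much more is known for $n=2$. One has $J_{3,2}(N)\sim 18\pi^{-2}N^3\log N$ (Rogovskaya; see [BB]). For general coefficients, Guth, Maldague and Wang [GMW] obtained a polylogarithmic loss, which was improved in [GLY]. The sharp single logarithm was recently proved by Deng, Fan, Guo, Guo and Luo [DFGGL], who also obtained a weak $L^6$ estimate, and by Li and Yung [LY].

### New results

**Theorem 1.** For each $n\ge2$ there is a constant $C_n$ such that, for all $N\ge1$, all complex numbers $a_t$ with $|a_t|\le1$, and all $\lambda>0$,
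$$\Big|\Big\{\alpha\in\mathbb T^n:\ \Big|\sum_{t=1}^Na_te(\alpha\cdot\gamma(t))\Big|\ge\lambda\sqrt N\Big\}\Big|\le C_n\lambda^{-n(n+1)} .$$

This is sharp up to the constant: when $a_t=1$, the sum has modulus at least $N/2$ on a set of measure $\gg N^{-s}$.

**Theorem 2.** For every $n\ge2$,
$$J_{s,n}(N)\ll_n N^s\log(2N).$$
More generally, if $|a_t|\le1$ and $q$ is real with $|q-2s|\le1$, then
$$\int_{\mathbb T^n}\Big|\sum_{t=1}^Na_te(\alpha\cdot\gamma(t))\Big|^qd\alpha\ll_n\big(N^{q/2}+N^{q-s}\big)\min\Big\{\log (2N),\frac1{|q-2s|}\Big\}.$$

Both theorems are new for every $n\ge3$. The logarithm is necessary for $n=2$. For $n\ge3$ one expects $J_{s,n}(N)\ll N^s$ (see [W2, §1]). We do not prove that. Theorem 1 is its weak-type form: each dyadic range of values of the sum contributes $O(N^s)$.

### The method

Our starting point is the key idea of Maldague's square function theorem for the moment curve [M], which builds on [GMW] and [GM]. One locates the finest scale at which the square function becomes large. At that scale its high-frequency part is large, and this part has Fourier support on a cone. A cone estimate bounds the size of the set where this happens, and multilinear restriction controls the function locally on that set.

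We use this idea to obtain structural information: *apart from an exceptional set with a power saving, the large values of a Weyl sum are locally very sparse* (§§3–4). The power saving absorbs all $\varepsilon$-losses. On suitably sparse sets we then prove a Bessel inequality that passes from one scale to the next with constant exactly $1$ (§5). The exceptional sets at different scales are summable, and a bootstrap finishes the proof (§6).

We work with congruence classes, as in [W2] and [GLY]. The cone estimate in §3 is a weighted form of refined decoupling, in the spirit of [GIOW], and is proved by the iteration of Pramanik and Seeger [PS]. In §4 we use the broad–narrow dichotomy of Bourgain and Guth [BG] and a version of Linnik's lemma. The duality argument in §5 is that of the large sieve.

## 2. Preliminaries

Let $p$ be the least prime greater than $n$. Implicit constants depend only on $n$ and on any displayed subscripts. We write $|E|$ for the Haar measure of $E\subset\mathbb T^n$.

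### Classes and rescaling

Let $\mathcal T_k$ be the set of residue classes modulo $p^k$, and let $c_\tau$ be the least nonnegative element of $\tau\in\mathcal T_k$. A *sum of length $p^L$* is a function
$$f(\alpha)=\sum_{0\le t<p^L}a_te(\alpha\cdot\gamma(t)),\qquad |a_t|\le1 .$$
Let $f_\tau$ be the part of this sum with $t\in\tau$, and define the square functions
$$g_k=\sum_{\tau\in\mathcal T_k}|f_\tau|^2 .$$
Note that $g_k\le p^L$ for $k\ge L$.

For $\tau\in\mathcal T_k$, define the integer matrix $A_\tau$ by the polynomial identity
$$\alpha\cdot\gamma(c_\tau+p^ku)=\alpha\cdot\gamma(c_\tau)+(A_\tau\alpha)\cdot\gamma(u).$$
It equals $\operatorname{diag}(p^k,p^{2k},\dots,p^{nk})$ times a unipotent integer matrix. We regard it as a measure-preserving endomorphism of $\mathbb T^n$ and denote its kernel by $H_\tau$. With $B_k=(p^{-k}\mathbb Z/\mathbb Z)^n$, we have
$$\#H_\tau=p^{sk},\qquad B_k\subset H_\tau\subset B_{nk}.\tag{2.1}$$
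If $\sigma\in\mathcal T_l$, the classes of $\mathcal T_{l+j}$ inside $\sigma$ are $\tau=c_\sigma+p^l\omega$ with $\omega\in\mathcal T_j$. For these,
$$A_\tau=A_\omega A_\sigma,\qquad H_\sigma\subset H_\tau=A_\sigma^{-1}H_\omega.\tag{2.2}$$
The defining identity also gives
$$f_\tau(\alpha+h)=e(h\cdot\gamma(c_\tau))f_\tau(\alpha)\qquad(h\in H_\tau).\tag{2.3}$$
If $k\le L$, then $|f_\tau(\alpha)|=|f^\tau(A_\tau\alpha)|$, where $f^\tau$ is the sum of length $p^{L-k}$ with coefficients $a_{c_\tau+p^ku}$.

### The bootstrap constant

Fix an integer $L_0$. From now on all sums have length $p^L$ with $L\le L_0$. Let $\Phi$ be the least constant such that
$$|\{|f|^2\ge\lambda p^L\}|\le\Phi\lambda^{-s}$$
for all such sums and all $\lambda>0$. Since $|f|\le p^L$, we have $\Phi\le p^{sL_0}<\infty$. We shall prove that $\Phi\ll1$. No implicit constant will depend on $L_0$.

By rescaling, for $k\le L$ and $X>0$,
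$$|\{|f_\theta|^2\ge X\}|\le\Phi\,(p^{L-k}/X)^s\qquad(\theta\in\mathcal T_j,\ j\ge k).\tag{2.4}$$
The case $j>k$ follows from the case $j=k$ by setting some coefficients equal to zero.

### The external input

We use one deep result: $p$-adic decoupling, with an $\varepsilon$-loss, in degree $d=n-1$. Note that $r=d(d+1)/2$.

For $b\ge1$, a finitely supported complex sequence $(x_u)_{u\in\mathbb Z}$, and $\omega\in\mathcal T_b$, put
$$F_\omega(y)=\sum_{u\in\omega}x_u\,e\Big(\frac{y_1u+\dots+y_du^d}{p^{db}}\Big),\qquad y\in(\mathbb Z/p^{db}\mathbb Z)^d .$$
Let $\mathbb E_y$ denote the average over $y$.

**Theorem W** (Wooley). For each $\varepsilon>0$ there is $b=b(n,\varepsilon)\ge1$ such that, for all $(x_u)$ and all positive numbers $w_\omega$,
$$\frac{\mathbb E_y|\sum_\omega F_\omega|^{2r}}{(\sum_\omega w_\omega)^{r-1}}\le p^{\varepsilon b}\sum_{\omega\in\mathcal T_b}\frac{\mathbb E_y|F_\omega|^{2r}}{w_\omega^{r-1}} .\tag{2.5}$$

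For the weights $w_\omega=\sum_{u\in\omega}|x_u|^2$, this is [W2, Theorem 3.1 and Corollary 3.2], with $k=d$, $B=db$, $H=b$ and $\varphi_j(t)=t^j$. The implicit constant there is absorbed by taking $b$ large.

General weights reduce to this case. In each $\omega$, choose $u$ such that $u$ and $u+p^{db}$ lie outside the support, and give these two integers opposite coefficients. This leaves $F_\omega$ unchanged and increases $\sum_{u\in\omega}|x_u|^2$ by any desired amount. We can therefore make these sums a large common multiple of the given weights. Such a multiple cancels in (2.5).

Alternatively, (2.5) follows by Hölder's inequality from $\ell^2$ decoupling for the $p$-adic moment curve [JL, Theorem 6.1]. For $n=2$ it is Parseval's identity.

## 3. The high part of the square function

Fix $\varepsilon>0$, take $b$ from Theorem W, and put $Q=p^{db}$. Let $k\ge0$, and let $\rho$ be a reduced residue modulo $Q$. For $\tau\in\mathcal T_k$ define
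$$G_\tau^\rho=\sum_{\theta\in\mathcal T_{k+db},\ \theta\subset\tau}f_{\theta+\rho p^k}\overline{f_\theta},\qquad W_\tau=\sum_{\theta\in\mathcal T_{k+db},\ \theta\subset\tau}|f_\theta|^2 .$$
Then $|G^\rho_\tau|\le W_\tau$ by Cauchy–Schwarz, and $\sum_\tau W_\tau=g_{k+db}$.

Expanding the squares shows that $g_k-g_{k+1}$ is the contribution of the pairs $t,t'$ for which $p^k$ exactly divides $t-t'$. Hence
$$g_k-g_{k+1}=\sum_\rho\sum_{\tau\in\mathcal T_k}G^\rho_\tau.\tag{3.1}$$
This is the high part of $g_k$. Its frequencies $\gamma(t)-\gamma(t')$ are $p$-adically close to the cone generated by $\gamma'$.

**Lemma 3** (weighted cone estimate). Let $\nu>0$, and let $\chi_\tau$ be the indicator function of $\{W_\tau>\nu\}$. Then
$$\int_{\mathbb T^n}\frac{|\sum_{\tau\in\mathcal T_k}\chi_\tau G^\rho_\tau|^{2r}}{(g_{k+db}+p^k\nu)^{r-1}}\ll_\varepsilon p^{\varepsilon k}\sum_{\tau\in\mathcal T_k}\int_{\mathbb T^n}\chi_\tau W_\tau^{r+1}.$$

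*Proof.* For $l\le k$ and $\sigma\in\mathcal T_l$, put
$$\Gamma_\sigma=\sum_{\tau\subset\sigma}\chi_\tau G^\rho_\tau,\qquad w_\sigma=\sum_{\tau\subset\sigma}(W_\tau+\nu),\qquad I_l=\sum_{\sigma\in\mathcal T_l}\int|\Gamma_\sigma|^{2r}w_\sigma^{1-r},$$
where $\tau$ runs over $\mathcal T_k$. We must bound $I_0$. We claim that
$$I_l\le p^{\varepsilon b}I_{l+b}\qquad\text{if } l\le k-db.\tag{3.2}$$

Fix $\sigma\in\mathcal T_l$ and write $c=c_\sigma$. For $y\in\{0,\dots,Q-1\}^d$, let $h(y)\in\mathbb T^n$ be the vector of nonconstant coefficients of the polynomial
$$R_y(t)=\frac{p^{l-k}}{Q}\sum_{i=1}^dy_i\Big(\frac{t-c}{p^l}\Big)^{i+1}.$$
Suppose that $t=c+p^lu$ and $t'=c+p^lu'$ satisfy $t-t'=p^kz$ with $z\in\mathbb Z$. Then $u-u'=p^{k-l}z$ is divisible by $Q$. Factoring $u^{i+1}-u'^{\,i+1}$ gives
$$h(y)\cdot(\gamma(t)-\gamma(t'))\equiv R_y(t)-R_y(t')\equiv\frac zQ\sum_{i=1}^d(i+1)y_iu^i\pmod 1.\tag{3.3}$$

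Taking $z\equiv0\pmod Q$ shows that $W_\tau$, and hence $\chi_\tau$, is invariant under translation by $h(y)$ for each $\tau\subset\sigma$.

Now take $z\equiv\rho\pmod Q$, and fix $\alpha$. For $\sigma'=c+p^l\omega$ with $\omega\in\mathcal T_b$, we obtain
$$\Gamma_{\sigma'}(\alpha+h(y))=\sum_{u\in\omega}x_u\,e\Big(\frac1Q\sum_{i=1}^d\rho(i+1)y_iu^i\Big),$$
with coefficients $x_u$ independent of $y$. Each $\rho(i+1)$ is a unit modulo $Q$, because $p>n$. After a change of variables in $y$, we may therefore apply (2.5) with the weights $w_{\sigma'}(\alpha)$. This gives
$$\mathbb E_y\big(|\Gamma_\sigma|^{2r}w_\sigma^{1-r}\big)(\alpha+h(y))\le p^{\varepsilon b}\sum_{\sigma'\subset\sigma}\mathbb E_y\big(|\Gamma_{\sigma'}|^{2r}w_{\sigma'}^{1-r}\big)(\alpha+h(y)).$$
Integrating in $\alpha$ and summing over $\sigma$ proves (3.2).

Iterating (3.2) gives $I_0\le p^{\varepsilon k}I_l$ for some $l$ with $0\le k-l<db$. By Hölder's inequality and $w_\sigma\ge w_\tau$, we have $I_l\le Q^{2r-1}I_k$. Finally, $I_k\le\sum_\tau\int\chi_\tau W_\tau^{r+1}$. ∎

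**Proposition 4.** For every $\varepsilon>0$, $k\ge0$ and $\lambda\ge2$,
$$|\{g_k\ge\lambda p^L\}|\ll_\varepsilon\Phi\lambda^{-s}p^{-(r-\varepsilon)k}.$$

*Proof.* We may assume $\varepsilon<1/2$. Put
$$X=\lambda p^L,\qquad X_j=\frac X2\Big(1+\frac1{j+1}\Big),\qquad\delta_j=\frac1{2(j+1)(j+2)} .$$
Suppose $g_k(\alpha)\ge X$, and let $j\ge k$ be the largest index with $g_j(\alpha)\ge X_j$. This index exists and is less than $L$, because $g_i\le X/2<X_i$ for $i\ge L$. By maximality, $\alpha$ belongs to
$$\Omega_j=\{g_j-g_{j+1}\ge\delta_jX,\quad g_{j+db}\le X\}.$$

Apply (3.1) at level $j$, with $\nu=\delta_jX/(2Qp^j)$. The terms with $W_\tau\le\nu$ contribute at most $\delta_jX/2$. Thus at each point of $\Omega_j$ there is some $\rho$ with
$$\Big|\sum_{\tau\in\mathcal T_j}\chi_\tau G_\tau^\rho\Big|\ge\frac{\delta_jX}{2Q}.$$
Also $g_{j+db}+p^j\nu\le2X$ on $\Omega_j$.

Each $W_\tau$ is a sum of $Q$ terms $|f_\theta|^2$, so (2.4) gives $|\{W_\tau\ge x\}|\ll_\varepsilon\Phi(p^{L-j}/x)^s$. Since $r+1<s$, it follows that
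$$\int\chi_\tau W_\tau^{r+1}\ll_\varepsilon\Phi\,p^{s(L-j)}\nu^{r+1-s}.$$
Chebyshev's inequality and Lemma 3 now yield
$$\begin{aligned}|\Omega_j|&\ll_\varepsilon(\delta_jX)^{-2r}X^{r-1}\cdot p^{\varepsilon j}p^j\cdot\Phi\,p^{s(L-j)}(\delta_jXp^{-j})^{r+1-s}\\&=\Phi\lambda^{-s}\delta_j^{1-r-s}p^{-(r-\varepsilon)j}\ \ll_\varepsilon\ \Phi\lambda^{-s}p^{-(r-2\varepsilon)j}.\end{aligned}$$
Sum over $j\ge k$ and rename $\varepsilon$. ∎

## 4. Large values are locally sparse

In this section $b$ is a free parameter.

**Lemma 5** (local multilinear restriction). Let $1\le b\le k$. For every $\alpha$,
$$p^{-nk}\sum_{h\in B_k}\ \sum_{\substack{\sigma_1,\dots,\sigma_n\in\mathcal T_b\\ \text{distinct}}}\ \prod_{i=1}^n|f_{\sigma_i}(\alpha+h)|^2\le p^{2rb}g_k(\alpha)^n .$$

*Proof.* Fix distinct classes $\sigma_1,\dots,\sigma_n$. By (2.1) and (2.3),
$$\prod_if_{\sigma_i}(\alpha+h)=\sum_{\tau_i\in\mathcal T_k,\ \tau_i\subset\sigma_i}e\Big(h\cdot\sum_i\gamma(c_{\tau_i})\Big)\prod_if_{\tau_i}(\alpha).$$
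Suppose that $t_i,t_i'\in\sigma_i$ and $\sum\gamma(t_i)\equiv\sum\gamma(t'_i)\pmod{p^k}$. Since $p>n$, Newton's identities give $\prod_j(T-t_j)\equiv\prod_j(T-t'_j)\pmod{p^k}$.

Put $T=t_i'$. For $j\ne i$, the factor $t_i'-t_j$ is not divisible by $p^b$. Hence $t_i'-t_i$ has $p$-adic valuation at least $k-(n-1)b$.

Each character of $B_k$ therefore occurs in the displayed sum at most $p^{n(n-1)b}=p^{2rb}$ times. By Parseval and Cauchy–Schwarz, the mean square over $h$ is at most $p^{2rb}\prod_i\sum_{\tau\subset\sigma_i}|f_\tau(\alpha)|^2$. Now sum over the $\sigma_i$. ∎

Set $D=2s+8n$.

**Proposition 6.** Let $0<\eta\le1$, let $1\le k\le m\le L$ be integers, and let $f$ have length $p^L$. The set $E=\{|f|^2\ge p^{m+L}\}$ has a Borel subset $E^*$ such that:

1. $|E\setminus E^*|\ll_\eta\Phi\,p^{-sm}p^{-\eta k}$;
2. every coset of $B_k$ contains $O(p^{D\eta k})$ points of $E^*$.

*Proof.* Put $X=p^{m+L}$, $b=\lceil\eta k\rceil$ and $K=p^b$. Then $p^{\eta k}\le K\le p^{\eta k+1}$.

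Call $\alpha\in E$ *narrow* if $|f_\sigma(\alpha)|\ge\sqrt X/(2n)$ for some $\sigma\in\mathcal T_b$. By (2.4), the narrow points have measure
$$\ll K\Phi(p^{L-b}/X)^s=\Phi p^{-sm}K^{1-s}\le\Phi p^{-sm}p^{-\eta k}.$$

Let $E'$ be the rest of $E$. At a point of $E'$, at least $n$ classes $\sigma\in\mathcal T_b$ satisfy $|f_\sigma|\ge\sqrt X/(2K)$. Otherwise we would have $|f|\le(n-1)\sqrt X/(2n)+\sqrt X/2<\sqrt X$.

The function $Z=p^kg_k/X$ is $B_k$-invariant, and Lemma 5 gives
$$\#\big(E'\cap(\alpha+B_k)\big)\le4^nK^{2s}Z(\alpha)^n.\tag{4.1}$$
Define $E^*=E'\cap\{Z<2K^8\}$. Property 2 follows from (4.1).

For property 1, let $R=2^iK^8$ with $i\ge1$. Average (4.1) over cosets of $B_k$, and then apply Proposition 4 with $\lambda=Rp^{m-k}\ge2$ and $\varepsilon=\eta$. Since $s=n+r$, this gives
$$\begin{aligned}|E'\cap\{R\le Z<2R\}|&\ll p^{-nk}K^{2s}R^n\,|\{Z\ge R\}|\\&\ll_\eta p^{-nk}K^{2s}R^n\cdot\Phi R^{-s}p^{-s(m-k)}p^{-(r-\eta)k}\\&=\Phi p^{-sm}K^{2s}R^{-r}p^{\eta k}.\end{aligned}$$
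The sum over $i$ is $\ll_\eta\Phi p^{-sm}K^{2s-8r}p^{\eta k}$. As $8r-2s=3n^2-5n\ge2$, property 1 follows. ∎

## 5. An exact Bessel inequality

The group $\Lambda=\{(i/p,0,\dots,0):0\le i<p\}$ is contained in $H_\sigma$ for every $\sigma\in\mathcal T_1$. Call $h\in\mathbb T^n$ *singular* if
$$h\in\Big(\bigcup_{\sigma\in\mathcal T_1}H_\sigma\Big)\setminus\Lambda .$$

**Lemma 7.** Let $M\subset\mathbb T^n$ be a Borel set in which no two points have singular difference. Then
$$\int_M|f|^2\le p^{1-s}\sum_{\sigma\in\mathcal T_1}\int_{M+H_\sigma}|f_\sigma|^2 .$$

*Proof.* Let $\psi=f\mathbf 1_M$, and put
$$\psi_\sigma(\alpha)=\sum_{h\in H_\sigma}e(-h\cdot\gamma(c_\sigma))\,\psi(\alpha+h).$$
This function vanishes outside $M+H_\sigma$. By (2.3), $\langle f_\sigma,\psi_\sigma\rangle=p^s\langle f_\sigma,\psi\rangle$. Expanding the squares gives
$$\sum_\sigma\|\psi_\sigma\|_2^2=p^s\sum_h\Big(\sum_{\sigma:\,h\in H_\sigma}e(-h\cdot\gamma(c_\sigma))\Big)\int\psi(\alpha+h)\overline{\psi(\alpha)}\,d\alpha .$$
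If $h$ is singular, the integral vanishes by hypothesis. If $h\in\Lambda\setminus\{0\}$, the inner sum is a complete sum of a nontrivial character modulo $p$, so it vanishes. Only $h=0$ remains, and so $\sum_\sigma\|\psi_\sigma\|_2^2=p^{s+1}\|\psi\|_2^2$. Therefore
$$\|\psi\|_2^2=\langle f,\psi\rangle=p^{-s}\sum_\sigma\langle f_\sigma,\psi_\sigma\rangle\le p^{(1-s)/2}\Big(\sum_\sigma\int_{M+H_\sigma}|f_\sigma|^2\Big)^{1/2}\|\psi\|_2 .$$
This proves the lemma. ∎

The next lemma shows that a given difference becomes singular for very few rescalings.

**Lemma 8.** Let $h\in\mathbb T^n$ and $j\ge0$. There are at most $n-1$ classes $\omega\in\mathcal T_j$ for which $A_\omega h$ is singular. There are none unless $h\in B_{n(j+1)}$.

*Proof.* The second assertion follows from (2.1) and (2.2). For the first, we may therefore assume that $h$ is represented by a nonzero vector in $\mathbb Z[1/p]^n$.

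Let $R(t)=h\cdot\gamma(t)$. Let $z_i$ be the roots of $R'$, with multiplicity, in an algebraic closure of $\mathbb Q_p$. There are at most $n-1$ of them. Each root satisfies $|c_\omega-z_i|_p\le p^{-j}$ for at most one $\omega\in\mathcal T_j$. It suffices to show that $A_\omega h$ is not singular when $|c_\omega-z_i|_p>p^{-j}$ for all $i$.

Write $R(c_\omega+p^ju)-R(c_\omega)=\sum_{l=1}^n\beta_lu^l$. Then $\beta\in\mathbb Z[1/p]^n$ represents $A_\omega h$. Differentiating in $u$ gives
$$\sum_{l=1}^nl\beta_lu^{l-1}=\beta_1\prod_i\Big(1+\frac{p^ju}{c_\omega-z_i}\Big),\qquad\beta_1\ne0 .$$
Since $p>n$, it follows that $|\beta_l|_p<|\beta_1|_p$ for all $l\ge2$.

Suppose that $\beta\in H_\sigma$ for some $\sigma\in\mathcal T_1$. The first coordinate of $A_\sigma\beta$, namely $p\sum_ll\beta_lc_\sigma^{l-1}$, is then an integer. Its $p$-adic absolute value is $p^{-1}|\beta_1|_p$. Thus $|\beta_1|_p\le p$, and $|\beta_l|_p\le1$ for $l\ge2$. This says that $\beta\in\Lambda$ modulo $\mathbb Z^n$, so $A_\omega h$ is not singular. ∎

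## 6. Proof of Theorem 1

Fix
$$\eta=\frac1{16nD},\qquad\eta_0=\frac{\eta}{12nD}.$$
Let $\kappa\ge8n$ be an integer, to be chosen at the end. **Implicit constants in this section do not depend on $\kappa$.** We shall prove that, for every sum $f$ of length $p^L$ and every integer $m\ge0$,
$$p^{sm}\,|\{|f|^2\ge2p^{m+L}\}|\ll p^{3ns\kappa}+\Phi\,p^{-\eta\kappa/(4D)}.\tag{6.1}$$
This is trivial if $m<3n\kappa$, and the set is empty if $m>L$. So assume $3n\kappa\le m\le L$.

### Step 1. Normalization

For $0\le k\le m$ and $\tau\in\mathcal T_k$, put
$$v_\tau=\frac{|f_\tau|^2}{p^{m+L-2k}} .$$
Regard $v(\tau,\alpha)=v_\tau(\alpha)$ as a function on $\mathcal T_k\times\mathbb T^n$. For a subset $Y$ of this space, with fibres $Y_\tau\subset\mathbb T^n$, define
$$\mu_k(Y)=p^{s(m-k)}p^{-k}\sum_{\tau\in\mathcal T_k}|Y_\tau| .$$
By (2.4),
$$\mu_k\{v\ge x\}\le\Phi x^{-s}\qquad(x>0).\tag{6.2}$$
Let $E_k=\{v\ge1\}\subset\mathcal T_k\times\mathbb T^n$. Its fibre over $\tau$ is
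$$A_\tau^{-1}\big\{|f^\tau|^2\ge p^{(m-k)+(L-k)}\big\}.$$
The left side of (6.1) is $\mu_0\{v\ge2\}$.

### Step 2. Sparse subsets

At level $0$, apply Proposition 6 to $f$ with scale $3n\kappa$ and parameter $\eta_0$. We obtain a set $S_{\mathbb Z}$, indexed by the unique class $\mathbb Z\in\mathcal T_0$, which we also write as $E_0^*\subset E_0$. It satisfies
$$\mu_0(E_0\setminus E_0^*)\ll\Phi p^{-\eta\kappa/(4D)},\qquad\sup_x\#\big(S_{\mathbb Z}\cap(x+B_{3n\kappa})\big)\ll p^{\eta\kappa/4}.\tag{6.3}$$

Now let $\kappa\le k<m-\kappa$, and put $\Delta_k=\min(k,m-k)\ge\kappa$. For each $\tau\in\mathcal T_k$, apply Proposition 6 to $f^\tau$, with $m-k$ in place of $m$, with scale $\Delta_k$, and with parameter $\eta$. Call the resulting set $S_\tau$, and let $E_k^*\subset E_k$ have fibres $A_\tau^{-1}S_\tau$. Then
$$\mu_k(E_k\setminus E_k^*)\ll\Phi p^{-\eta\Delta_k},\qquad\sup_x\#\big(S_\tau\cap(x+B_{\Delta_k})\big)\ll p^{\Delta_k/(16n)}.\tag{6.4}$$

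### Step 3. Following the large values through the scales

We define sets $U_k\subset\mathcal T_k\times\mathbb T^n$ for $\kappa\le k\le m-\kappa$. Start with
$$U_{\kappa,\tau}=S_{\mathbb Z}+H_\tau\qquad(\tau\in\mathcal T_\kappa).$$
Given $U_k$ with $k<m-\kappa$, define
$$\begin{aligned}\Sigma_{k,\tau}&=\{\alpha\in U_{k,\tau}:\ A_\tau(\alpha-\alpha')\text{ is singular for some }\alpha'\in U_{k,\tau}\},\\ M_k&=(U_k\cap E_k^*)\setminus\Sigma_k,\\ U_{k+1,\tau'}&=M_{k,\tau}+H_{\tau'}\qquad(\tau'\in\mathcal T_{k+1},\ \tau'\subset\tau).\end{aligned}$$
All these sets are Borel, and their fibres over $\tau$ are $H_\tau$-invariant.

By induction and (2.2), whenever $l=0$ or $\kappa\le l<k$, we have
$$U_{k,\tau}\subset A_\sigma^{-1}S_\sigma+H_\tau\qquad(\sigma\in\mathcal T_l,\ \tau\subset\sigma).\tag{6.5}$$

### Step 4. Singular pairs are rare

We claim that
$$\mu_k(\Sigma_k)\ll\Phi p^{-\eta\Delta_k}\qquad(\kappa\le k<m-\kappa).\tag{6.6}$$

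Let $l$ be a level allowed in (6.5), and put $j=k-l$. Suppose that, for each $\sigma\in\mathcal T_l$, every coset of $B_{n(j+1)}$ contains at most $V$ points of $S_\sigma$. For $\omega\in\mathcal T_j$, define
$$S_{\sigma,\omega}=\{x\in S_\sigma:\ A_\omega(x-x')\text{ is singular for some }x'\in S_\sigma\}.$$
By Lemma 8, each $x\in S_\sigma$ lies in at most $(n-1)V$ of these sets. Hence
$$\sum_\omega|S_{\sigma,\omega}|\le nV|S_\sigma|\le nV\Phi p^{-s(m-l)} .$$

Let $\tau=c_\sigma+p^l\omega$, and let $\alpha\in\Sigma_{k,\tau}$ have partner $\alpha'$. By (6.5) and (2.2), there are $x,x'\in S_\sigma$ with $A_\sigma\alpha\in x+H_\omega$ and $A_\sigma\alpha'\in x'+H_\omega$. Then $A_\omega(x-x')=A_\tau(\alpha-\alpha')$ is singular. Thus
$$\Sigma_{k,\tau}\subset A_\sigma^{-1}(S_{\sigma,\omega}+H_\omega),\qquad\text{so}\qquad|\Sigma_{k,\tau}|\le p^{sj}|S_{\sigma,\omega}|.$$
Summing over $\omega$ and $\sigma$ gives
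$$\mu_k(\Sigma_k)\le p^{s(m-k)-k}\cdot p^l\cdot p^{sj}\cdot nV\Phi p^{-s(m-l)}=nV\Phi p^{-j}.\tag{6.7}$$
It remains to choose $l$.

*Case $k\le2\kappa$.* Take $l=0$ and $j=k$. Then $n(j+1)\le3n\kappa$, so (6.3) allows $V\ll p^{\eta\kappa/4}\le p^{k/2}$. By (6.7), $\mu_k(\Sigma_k)\ll\Phi p^{-k/2}$.

*Case $k>2\kappa$.* Take $j=\lceil\Delta_k/(4n)\rceil$ and $l=k-j$. Since $\Delta_k\ge8n$, we have
$$j\le\Delta_k/4,\qquad n(j+1)\le\Delta_k/2 .$$
Hence $\kappa\le l<k$ and $\Delta_k/2\le\Delta_l\le2\Delta_k$. So (6.4) at level $l$ allows $V\ll p^{\Delta_k/(8n)}$. By (6.7), $\mu_k(\Sigma_k)\ll\Phi p^{-\Delta_k/(8n)}$.

In both cases (6.6) follows.

### Step 5. An almost monotone quantity

Define
$$\mathcal E_k=\int_{U_k}(v-1)_+\,d\mu_k .$$
Let $\kappa\le k<m-\kappa$ and $\tau\in\mathcal T_k$. By construction, no two points of $A_\tau M_{k,\tau}$ have singular difference. Apply Lemma 7 to this set and to $f^\tau$, and pull back by $A_\tau$. In our normalization the result is
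$$\int_{M_{k,\tau}}v_\tau\le p^{-s-1}\sum_{\tau'\subset\tau}\int_{U_{k+1,\tau'}}v_{\tau'},$$
where $\tau'$ runs over the $p$ subclasses of $\tau$ in $\mathcal T_{k+1}$. Summing over $\tau$ gives
$$\int_{M_k}v\,d\mu_k\le\int_{U_{k+1}}v\,d\mu_{k+1}.$$

Since $H_\tau$ has index $p^s$ in $H_{\tau'}$, we also have $|U_{k+1,\tau'}|\le p^s|M_{k,\tau}|$. Hence $\mu_{k+1}(U_{k+1})\le\mu_k(M_k)$. Subtracting, we obtain
$$\int_{M_k}(v-1)\,d\mu_k\le\int_{U_{k+1}}(v-1)\,d\mu_{k+1}\le\mathcal E_{k+1}.\tag{6.8}$$

Put $Y_k=(E_k\setminus E_k^*)\cup\Sigma_k$ and $\delta=p^{-\eta\Delta_k}$. By (6.4) and (6.6), $\mu_k(Y_k)\ll\Phi\delta$. Together with (6.2), this gives
$$\int_{Y_k}v\,d\mu_k\le\delta^{-1/2}\mu_k(Y_k)+\int_{\{v>\delta^{-1/2}\}}v\,d\mu_k\ll\Phi\delta^{1/2}+\Phi\delta^{(s-1)/2}\ll\Phi\delta^{1/2}.$$

Now $U_k\cap E_k\subset M_k\cup Y_k$, and $v\ge1$ on $M_k$. So (6.8) yields
$$\mathcal E_k\le\mathcal E_{k+1}+O\big(\Phi p^{-\eta\Delta_k/2}\big).\tag{6.9}$$
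The coefficient of $\mathcal E_{k+1}$ is exactly $1$, so this can be iterated through any number of scales.

By Parseval, $\int v_\tau\le p^{k-m}\le1$ for $\tau\in\mathcal T_k$. Hence $\mathcal E_{m-\kappa}\le p^{s\kappa}$. The numbers $\Delta_k$ are at least $\kappa$ and take each value at most twice. Summing (6.9) therefore gives
$$\mathcal E_\kappa\ll p^{s\kappa}+\Phi p^{-\eta\kappa/2}.\tag{6.10}$$

### Step 6. Closing the bootstrap

Cauchy–Schwarz gives $v_{\mathbb Z}\le p^{-\kappa}\sum_{\tau\in\mathcal T_\kappa}v_\tau$. Consequently
$$\mathbf 1_{\{v_{\mathbb Z}\ge2\}}\le p^{-\kappa}\sum_{\tau\in\mathcal T_\kappa}(v_\tau-1)_+ .$$
Each $v_\tau$ is $H_\tau$-invariant. By (2.1) and (6.3), each coset of $H_\tau$ has $p^{s\kappa}$ points, of which $O(p^{\eta\kappa/4})$ lie in $S_{\mathbb Z}$. Averaging over these cosets gives
$$\int_{S_{\mathbb Z}}(v_\tau-1)_+\ll p^{\eta\kappa/4}p^{-s\kappa}\int_{U_{\kappa,\tau}}(v_\tau-1)_+ .$$
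Thus $\mu_0(\{v\ge2\}\cap E_0^*)\ll p^{\eta\kappa/4}\mathcal E_\kappa$. Combining this with (6.3) and (6.10), we get
$$\mu_0\{v\ge2\}\ll\Phi p^{-\eta\kappa/(4D)}+p^{(s+1)\kappa}+\Phi p^{-\eta\kappa/4}.$$
This proves (6.1).

Given $\lambda\ge2$, apply (6.1) with the integer $m\ge 0$ for which $2p^m\le\lambda<2p^{m+1}$. For $\lambda<2$, use the trivial bound $1$ for the measure. Taking the supremum over $f$, $L$ and $\lambda$ gives
$$\Phi\le Cp^{3ns\kappa}+Cp^{-\eta\kappa/(4D)}\,\Phi,$$
where $C$ depends only on $n$. Choose $\kappa=\kappa(n)$ so that the coefficient of $\Phi$ on the right is at most $1/2$. Since $\Phi$ is finite, we conclude that $\Phi\ll1$, uniformly in $L_0$.

Finally, given $N$, choose $L$ with $N<p^L\le pN$ and extend the coefficients by zero. Then $|f|\ge\lambda\sqrt N$ implies $|f|^2\ge(\lambda^2/p)p^L$. Theorem 1 follows. ∎

## 7. Proof of Theorem 2

Let $f=\sum_{t=1}^Na_te(\alpha\cdot\gamma(t))$. Since $|f|\le N$, Theorem 1 gives
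$$\int_{\mathbb T^n}|f|^q\le N^{q/2}\Big(1+qC_n\int_1^{\sqrt N}\lambda^{q-2s-1}\,d\lambda\Big).$$
The last integral is at most
$$\max\{1,N^{q/2-s}\}\cdot\min\{\log N,\ |q-2s|^{-1}\}.$$
This proves the general estimate. Taking $q=2s$ and $a_t=1$ gives $J_{s,n}(N)\ll_nN^s\log(2N)$. ∎

## References

[BB] V. Blomer and J. Brüdern, *The number of integer points on Vinogradov's quadric*, Monatsh. Math. 160 (2010), 243–256.

[BDG] J. Bourgain, C. Demeter and L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016), 633–682.

[BG] J. Bourgain and L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[DFGGL] Deng, Fan, Guo, Guo and Luo, preprint on sharp discrete restriction for the parabola (2026), as described in [LY, §1].

[GLY] S. Guo, Z. K. Li and P.-L. Yung, *Improved discrete restriction for the parabola*, Math. Res. Lett. 30 (2023).

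[GIOW] L. Guth, A. Iosevich, Y. Ou and H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

[GM] L. Guth and D. Maldague, *Small cap decoupling for the moment curve in $\mathbb R^3$*, Anal. PDE 17 (2024), 3551–3588.

[GMW] L. Guth, D. Maldague and H. Wang, *Improved decoupling for the parabola*, J. Eur. Math. Soc. 26 (2024).

[JL] B. Johnsrude and Z. Lin, *Restricted projections and Fourier decoupling in $\mathbb Q_p^n$*, arXiv:2406.19473.

[LY] Z. K. Li and P.-L. Yung, *An improved high-low method for the parabola*, arXiv:2609.33949.

[M] D. Maldague, *A sharp square function estimate for the moment curve in $\mathbb R^3$*, Invent. Math. 238 (2024).

[PS] M. Pramanik and A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[S] R. Schippa, *Decoupling for complex curves and improved decoupling for the cubic moment curve*, arXiv:2302.10884.

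[W1] T. D. Wooley, *The cubic case of the main conjecture in Vinogradov's mean value theorem*, Adv. Math. 294 (2016).

[W2] T. D. Wooley, *Nested efficient congruencing and relatives of Vinogradov's mean value theorem*, Proc. London Math. Soc. 118 (2019); arXiv:1708.01220.
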